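\documentclass[11pt, english]{smfart}
\usepackage{amssymb}
\newtheorem{theoreme}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemme}[proposition]{Lemma}
\newtheorem{remarque}[proposition]{Remark}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\PP{\mathbf P}
\def\QQ{\mathbf Q}
\def\HH{\mathcal H}
\def\TT{\mathcal T}
\def\GG{\mathcal G}
\def\LL{\mathcal L}
\def\e{\varepsilon}
\def\re{r_{\varepsilon}}

\begin{document}
\title[Quintic wave equation with Gaussian data]
{Gaussian data and a singular invariant measure for the quintic wave equation on the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The radial defocusing wave equation on the three dimensional ball is known to be almost surely globally solvable, for Gaussian data in $\cap_{s<1/2}H^s$, when the nonlinearity is subquintic. We treat the quintic equation. Global solutions exist almost surely at every temperature. At low temperature they are unique in an explicit class, they grow at most logarithmically, and their flow preserves a Gibbs measure which is singular with respect to the Gaussian one. For all higher powers we construct the Gibbs measure and a stationary global solution.
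\end{abstract}
\subjclass{35L71, 35R60, 37L50, 60H30}
\keywords{nonlinear wave equation, critical exponent, random data, invariant measures}
\maketitle

\section{Introduction}
Let $\Theta$ be the unit ball of $\R^3$ and let $\alpha>0$. We are interested in real radial solutions of
\begin{equation}\label{nlw}
(\partial_t^2-\Delta)w+|w|^\alpha w=0,\qquad (w,\partial_tw)|_{t=0}=(f_1,f_2),\qquad w|_{\R\times\partial\Theta}=0 .
\end{equation}
Write $r=|x|$, $z_n=\pi n$ and $e_n=\sqrt2\sin(z_nr)/r$. The space $H^\sigma_{rad}$ consists of the sums $\sum c_ne_n$ with $\sum z_n^{2\sigma}c_n^2<\infty$, and $\HH^\sigma=H^\sigma_{rad}\times H^{\sigma-1}_{rad}$. We call $w$ a \emph{global solution} if
\begin{itemize}
\item $(w,\partial_tw)\in C(\R;\HH^\sigma)$ for all $\sigma<1/2$;
\item $rw$ is locally H\"older continuous on $\R\times[0,1]$ of every order less than $1/2$, and vanishes at $r=0$ and $r=1$;
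\item the equation holds in the sense of distributions for $0<r<1$.
\end{itemize}
For $\alpha<5$ the nonlinearity is then locally integrable, and the equation holds across the origin too, because $rw$ vanishes there.

Let $\LL_T$ be the set of $1$-Lipschitz functions $h:\R\to(0,1]$ which equal $1$ outside $[-T,T]$. A global solution is \emph{admissible} if for every integer $T\geq1$ there is $K_T\in[0,\infty)$ such that
\begin{equation}\label{adm}
\iint_{h(t)<r<1}|w|^{3\alpha/2}\,r\,dr\,dt\leq\kappa_0\Big(\int_{-T}^T\frac{dt}{h(t)}+K_T\Big)\qquad\text{for all }h\in\LL_T .
\end{equation}
Here $\kappa_0>0$ is an absolute constant, fixed in Section~\ref{s.uniq}. The class is invariant under translation and reversal of time. For $\alpha<4$ it contains every global solution, since the H\"older condition gives $|w|^{3\alpha/2}r\leq\kappa_0r^{-2}+C_T$ for $|t|\le T$. For $\alpha=4$ the left side of \eqref{adm} is the Morawetz integral.

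\begin{theoreme}\label{thm1}
There is an absolute constant $\beta_0$ with the following property. Let $0<\alpha\leq4$ and $\beta>0$. Let $h_n,l_n$, $n\geq1$, be independent standard real Gaussians, and take
\begin{equation}\label{data}
f_1=\beta^{-1/2}\sum_{n\geq1}\frac{h_n}{z_n}e_n,\qquad f_2=\beta^{-1/2}\sum_{n\geq1}l_ne_n .
\end{equation}
\begin{enumerate}
\item[(i)] Almost surely, \eqref{nlw} has a global solution.
\item[(ii)] Suppose that $\alpha<4$, or that $\alpha=4$ and $\beta\geq\beta_0$. Almost surely, \eqref{nlw} has exactly one admissible global solution, and for every $\sigma<1/2$
\begin{equation}\label{growth}
\|(w,\partial_tw)(t)\|_{\HH^\sigma}\leq C(\sigma,f_1,f_2)\,\big(\log(2+|t|)\big)^{1/2}.
\end{equation}
\end{enumerate}
\end{theoreme}

\begin{remarque}
For every $\beta$, the norms $\|f_1\|_{L^6}$ and $\|r^{1/2}f_1\|_{L^\infty}$, which are critical when $\alpha=4$, are almost surely infinite. A large $\beta$ therefore does not make the data small in these norms. We have not computed $\beta_0$. For $\alpha=4$ and $\beta<\beta_0$ we prove neither uniqueness nor \eqref{growth} for the data \eqref{data}.
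\end{remarque}

The solutions in (ii) form a flow which preserves a Gibbs measure $\rho$. We construct $\rho$ for all $\alpha>0$ and $\beta>0$, and show that it is singular with respect to the law of \eqref{data} exactly when $\alpha\geq4$. For all $\alpha$ and $\beta$, including the energy supercritical range, $\rho$-almost every datum has a global solution satisfying \eqref{growth}, although we claim no uniqueness outside the cases in (ii). This is Theorem~\ref{thm2} below. For $\alpha=4$, part (i) follows from a deterministic result, Theorem~\ref{thm3}.

For the data \eqref{data} with $\beta=1$, Burq and Tzvetkov \cite{BT1} proved global well-posedness, logarithmic growth and invariance of the Gibbs measure when $\alpha<2$, following the strategy of Bourgain \cite{Bo}. They reached $\alpha<3$ for the Cauchy problem in \cite{BT2}, and de Suzzoni \cite{dS} proved invariance for $\alpha=2$. Bourgain and Bulut \cite{BB} obtained global solutions, as limits of the Galerkin approximations, for all $\alpha<4$. This is the best range known to us, and it is the whole range in which the Gibbs measure has a density. Random data results for the quintic equation on $\R^3$, such as \cite{OP}, concern other randomisations and regularity above $1/2$. Recently Oh, Tolomeo, Tzvetkov and Wang \cite{OTTW} constructed singular radial $\Phi^4$ measures in dimensions $d\geq4$ as subsequential limits. Their main results are static, and they expect analogues for other powers. Our Proposition~\ref{p.nu} is such an analogue, and like their construction it uses a cutoff at the origin and the Markov property in $r$.

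We work with the one dimensional equation for $rw$, as in \cite{Xu,Br}, and obtain stationary solutions by the compactness method (see \cite{BTT}). At $\alpha=4$ all scales near the origin contribute equally, and three further arguments are needed. The first combines the weighted inward energy identity of Dafermos--Rodnianski \cite{DR} and Shen \cite{Sh} with It\^o's formula in the variable $t+r$, and proves \eqref{adm}. The second derives uniqueness from \eqref{adm} by summing a Neumann series along causal chains. The third passes from $\rho$ to the singular Gaussian law, by showing that the stationary flow visits Gaussian data at exceptional times. Its model is the appearance of the incipient infinite cluster in dynamical percolation, due to Hammond, Pete and Schramm \cite{HPS}. In Theorem~\ref{thm3}, It\^o's formula is replaced by a position dependent version of Bourgain's high--low decomposition (see \cite{KPV} for the wave equation).

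\section{Reduction to one space dimension}
Set $v=\beta^{1/2}rw$ and $\lambda=\beta^{-\alpha/2}$. Then \eqref{nlw} becomes
\begin{equation}\label{eqv}
v_{tt}-v_{rr}+f(r,v)=0,\qquad f=\partial_xF,\quad F(r,x)=\frac{\lambda|x|^{\alpha+2}}{(\alpha+2)r^\alpha},
\end{equation}
with Dirichlet conditions at $r=0,1$. We write $u=(v,v_t)$ and $u(0)=(v_0,v_1)$, and identify $\HH^\sigma$ with the corresponding space of pairs of sine series. Let $\mu$ be the law of $u(0)$ for the data \eqref{data}. Under $\mu$, the function $v_0$ is a Brownian bridge, whose law we call $\mu_0$, and $\int_0^rv_1$ is an independent Brownian motion.

For $0<\e\leq1$ put $\re=r+\e$. Define $G_\e$ by $G_\e(0)=G_\e'(0)=0$ and $G_\e''(x)=(\alpha+1)\min(|x|,1/\e)^\alpha$. The regularised equation is
\begin{equation}\label{eqe}
v_{tt}-v_{rr}+f_\e(r,v)=0,\qquad f_\e=\partial_xF_\e,\quad F_\e(r,x)=\lambda\re^{-\alpha}G_\e(x).
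\end{equation}
The function $f_\e$ is globally Lipschitz in $x$. The function $F_\e$ is even and convex in $x$, and increases to $F$ as $\e\downarrow0$.

Extend $v$ and $v_t$ as odd $2$-periodic functions of $r$. The nonlinearity then becomes $f_\e(\langle r\rangle,v)$, where $\langle r\rangle={\rm dist}(r,2\Z)$. The \emph{profile} of the data is the $2$-periodic function
$$g(x)=\frac12\Big(v_0(x)+\int_0^xv_1\Big).$$
In the coordinates $a=t-r$, $b=t+r$, the quadrant $t,r\geq0$ is $\{|a|\leq b\}$. If $g$ is continuous, so is the solution of \eqref{eqe}, and d'Alembert's formula reads
\begin{equation}\label{dal}
v(a,b)=g(b)-g(a)+\int_{|a|}^bq(a,b')\,db',\qquad q(a,b)=-\frac14\int_{-b}^af_\e\,da' .
\end{equation}
Picard iteration shows that $v(a,b)$ depends only on $g|_{[-b,b]}$.

\section{The regularised equation and the Gibbs measures}
Define probability measures by
$$d\nu_\e=Z_\e^{-1}e^{-\int_0^1F_\e(r,v_0)dr}d\mu_0,\qquad d\rho_\e=Z_\e^{-1}e^{-\int_0^1F_\e(r,v_0)dr}d\mu .$$
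The following fact is classical (compare \cite{Zh}).

\begin{proposition}\label{p.inv}
Equation \eqref{eqe} has a global flow on $\HH^0$ which preserves $\rho_\e$.
\end{proposition}
\begin{proof}
The nonlinearity is globally Lipschitz on $L^2(0,1)$. So the flow is global and, by Gronwall's lemma, it is the pointwise limit of the Galerkin flows on the first $N$ modes. By Liouville's theorem and conservation of energy, these preserve the finite dimensional Gaussian measures weighted by $\exp(-\int F_\e)$. The weight is bounded and continuous on $L^2$. Test against a bounded continuous function and let $N\to\infty$.
\end{proof}

We use two results on log-concave functions. Marginals of log-concave functions are log-concave (Pr\'ekopa's theorem, see \cite{BL}). If a centred Gaussian measure is multiplied by an even log-concave function and normalised, the absolute moments of order $p\geq1$ of a linear functional do not increase \cite[Theorem 5.1]{BL}. Both extend to Brownian motions and bridges weighted by our convex potentials, through piecewise linear approximation. In particular, for $p\geq2$,
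\begin{equation}\label{BL}
\|v_0(r)-v_0(r')\|_{L^p(\nu_\e)}\leq C\sqrt p\,|r-r'|^{1/2}.
\end{equation}

\begin{proposition}\label{p.nu}
Let $\alpha,\lambda>0$. As $\e\to0$, $\nu_\e$ converges weakly on $C([0,1])$ to a measure $\nu$. It is equivalent to $\mu_0$ if $\alpha<4$, and singular with respect to $\mu_0$ if $\alpha\geq4$.
\end{proposition}
\begin{proof}
Tightness follows from \eqref{BL}. Let $\nu$ be a limit point. For $0<\delta<1$, let $\pi_{\delta,x}$ be the law of the bridge on $[\delta,1]$ from $x$ to $0$, weighted by $\exp(-\int_\delta^1F)$ and normalised. Let $\psi(\delta,x)$ be the normalising constant multiplied by the centred Gaussian density of variance $1-\delta$ at $x$. The Markov property and the locally uniform convergence of $F_\e$ on $[\delta,1]\times\R$ show that
\begin{equation}\label{mix}
\text{the law of $v_0|_{[\delta,1]}$ under $\nu$ is }\int\pi_{\delta,v_0(\delta)}\,d\nu .
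\end{equation}
By the Feynman--Kac formula and Girsanov's theorem, $\pi_{\delta,x}$ is the law of the diffusion $dX=\partial_x\log\psi(r,X)\,dr+dB$, $X(\delta)=x$. The drift is locally Lipschitz in $X$ for $r<1$, and nonincreasing by Pr\'ekopa's theorem. Two solutions driven by the same $B$ therefore never move apart. If $\Psi$ is a bounded Lipschitz function of $v_0|_{[\delta_0,1]}$, we deduce from \eqref{BL} and \eqref{mix} that $|\int\Psi d\nu-\int\Psi d\pi_{\delta,0}|\leq C_\Psi\delta^{1/2}$ for $\delta<\delta_0$. So the limit point is unique.

If $\alpha<4$, then $\int_0^1F(r,v_0)dr$ has finite $\mu_0$-expectation, and $\nu$ has a positive density by dominated convergence.

Let $\alpha\geq4$. Denote by $\E'$ the conditional $\mu_0$-expectation given all the values $v_0(2^{-k})$, and put
$$U_k=\int_{2^{-k-1}}^{2^{-k}}F(r,v_0)\,dr,\qquad R_n=\prod_{k<n}\frac{e^{-U_k}}{\E'e^{-U_k}},\qquad a_k=\frac{\E'e^{-U_k/2}}{(\E'e^{-U_k})^{1/2}}\leq1 .$$
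Then $\E'R_n^{1/2}=\prod_{k<n}a_k$. By scaling, $U_k=2^{k(\alpha-4)/2}\int_{1/2}^1F(r,B_k)dr$, where $B_k(r)=2^{k/2}v_0(2^{-k}r)$ is conditionally a bridge. Since Laplace transforms are log-convex, replacing the factor $2^{k(\alpha-4)/2}$ by $1$ can only increase $a_k$. After this replacement $a_k$ is a fixed continuous function of the two endpoints of $B_k$, and this function is everywhere less than $1$. By Fatou's lemma the endpoints are almost surely bounded along a subsequence. Hence $\prod a_k=0$, and $R_n\to0$ in $\mu_0$-probability. But \eqref{mix} gives $\int R_n^{-1}d\nu=1$, so $\nu(R_n<\eta)\leq\eta$ for all $n$ and $\eta$. The two measures are thus singular.
\end{proof}

The Gibbs measure $\rho$ is the product of $\nu$ with the law of the white noise $v_1$. Let $\mathcal X$ be the separable Fr\'echet space of the $v\in C(\R\times[0,1])$ such that $u\in C(\R;\HH^\sigma)$ for all $\sigma<1/2$. Let $\PP_\e$ be the law on $\mathcal X$ of the solution of \eqref{eqe} with data distributed according to $\rho_\e$.

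\begin{proposition}\label{p.tight}
Let $\alpha,\lambda>0$. The family $(\PP_\e)$ is tight. Every limit point $\PP$ as $\e\to0$ is invariant under time translations, gives $u(t)$ the law $\rho$, and is carried by global solutions satisfying \eqref{growth}.
\end{proposition}
\begin{proof}
We write $\|\cdot\|_p$ for the norm of $L^p(\PP_\e)$, $p\geq2$, and take $\tau=|t-t'|\leq1$. By Proposition~\ref{p.inv}, \eqref{BL} holds at all times and $v_t(t)$ is a white noise. Comparing $v$ with a smooth spatial average at scale $\tau$, we get
\begin{equation}\label{hold}
\|v(t,r)-v(t',r')\|_p\leq C\sqrt p\,(\tau+|r-r'|)^{1/2}.
\end{equation}
The sine coefficients $c_n(t)$ of $v$ satisfy $\|z_nc_n\|_p+\|\dot c_n\|_p\leq C\sqrt p$. Test \eqref{eqe} against $\sin(z_nr)$, smoothly cut off to $r\gtrsim\eta$. This gives
$$\|\dot c_n(t)-\dot c_n(t')\|_p\leq C\sqrt p\,\eta^{1/2}+Cp^{\alpha+1}n^2\eta^{-\alpha-2}\tau .$$
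With $\eta=\tau^{1/(\alpha+3)}$ the right side is at most $Cp^{\alpha+1}n^2\tau^{1/(2\alpha+6)}$, and the increments of $z_nc_n$ obey the same bound. We interpolate with the uniform bound and sum over $n$. For each $\sigma<1/2$ we find $\gamma>0$ such that
\begin{equation}\label{incr}
\big\|\|u(t)\|_{\HH^\sigma}\big\|_p\leq C\sqrt p,\qquad\big\|\|u(t)-u(t')\|_{\HH^\sigma}\big\|_p\leq Cp^{\alpha+1}\tau^\gamma .
\end{equation}
Kolmogorov's criterion and the compact embeddings between the $\HH^\sigma$ give tightness. Stationarity, the estimates \eqref{hold} and \eqref{incr}, and the equation in $0<r<1$ pass to the limit, and the marginal is $\rho$ by Proposition~\ref{p.nu}. So $\PP$ is carried by global solutions.

Chaining from the grid $2^{-m}\Z$ gives
$$\Big\|\sup_{0\leq t\leq1}\|u(t)\|_{\HH^\sigma}\Big\|_{L^p(\PP)}\leq C2^{m/p}\sqrt p+Cp^{\alpha+1}\sum_{j\geq m}2^{j/p-j\gamma}.$$
For $p\geq2/\gamma$ and $m$ a large multiple of $\log p$, this is $O(\sqrt p)$. The supremum thus has a Gaussian tail, and \eqref{growth} follows from stationarity and the Borel--Cantelli lemma.
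\end{proof}

\section{A Morawetz estimate}
In this section $\alpha=4$ and $\lambda\leq1$. All constants are absolute.

\begin{proposition}\label{p.mor}
There are $C_1\geq1$ and $C,c>0$ such that, for every limit point $\PP$ and every integer $T\geq1$, the variable
$$K_T=\sup_{h\in\LL_T}\Big(\iint_{h(t)<r<1}\frac{\lambda v^6}{r^5}\,dr\,dt-C_1\int_{-T}^T\frac{dt}{h(t)}\Big)_+$$
satisfies $\PP(K_T>x)\leq CTe^{-cx/T}$ for all $x>0$.
\end{proposition}
Since $w^6r=\beta^{-1}\lambda v^6r^{-5}$, the inequality \eqref{adm} holds with this $K_T$ as soon as $\beta\geq C_1/\kappa_0$.

\begin{proof}
To a dyadic interval $I$ we attach the cell $Q_I=I\times(|I|/2,|I|]$ in the $(t,r)$ plane. Let $I_0=[1/2,5/8)$. A \emph{tree} is a finite set $\TT$ of dyadic subintervals of $I_0$ which contains $I_0$ and the parent of each of its other elements. There are at most $4^n$ trees with $n$ elements. In Steps 1 to 3 we work with \eqref{eqe} on the triangle $|a|\leq b\leq3/4$, and $F_\e,f_\e$ are evaluated at $(r,v)$.

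\emph{Step 1: a reference measure.} Let $\QQ$ be the law of a planar Brownian motion $(v_0(r),\int_0^rv_1)$, $0\leq r\leq3/4$, weighted by $\exp(-\int_0^{1/8}F_\e)$ and normalised. Define $\psi_\e$ as we defined $\psi$, with $F_\e$ in place of $F$. For the data on $[0,3/4]$ we have
\begin{equation}\label{dens}
\frac{d\rho_\e}{d\QQ}=\frac{\exp(-\int_{1/8}^{3/4}F_\e)\,\psi_\e(3/4,v_0(3/4))}{\E_\QQ\,\psi_\e(1/8,v_0(1/8))}\leq C .
\end{equation}
Indeed the numerator is at most $1$, while $\psi_\e(1/8,\cdot)\geq c$ on $[-1,1]$ and $\E_\QQ v_0(1/8)^2\leq1/8$. Let $\mathcal F_b$ be generated by the data on $[0,b]$. Under $\QQ$, the process $g(b)$, $1/8\le b\le3/4$, is an $\mathcal F_b$-martingale with $d\langle g\rangle=db/2$. By \eqref{dal}, for fixed $a$ and $b\geq\max(|a|,1/8)$, the process $v(a,b)$ is adapted and $dv=dg+q\,db$.

\emph{Step 2: the weight.} Fix a tree $\TT$. Let $\chi$ be a smooth nondecreasing function, equal to $0$ for $b\leq1/8$ and to $1$ for $b\geq1/4$. Set
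$$H(b)=\frac14\min_{I\in\TT}\big(|I|+{\rm dist}(b,I)\big),\qquad\varphi=\chi(b)\min\big(1,\re/H(b)\big)^2 .$$
On $Q_I$, $I\in\TT$, we have $H(b)\leq|I|/2<r$, so $\varphi=1$ there. Since $|H'|\leq1/4$, and $H\geq1/16$ on the support of $\chi'$,
\begin{equation}\label{wt}
\varphi_a\leq0,\qquad\varphi_b\leq\frac{3\varphi}{2\re}+C\re^2 .
\end{equation}
If $|I|<{\rm dist}(b,I)\leq|I_0|$, then $I$ has an ancestor $I'$ with ${\rm dist}(b,I)\leq|I'|<2\,{\rm dist}(b,I)$. Hence $1/H\leq C+C\sum_{I\in\TT}|I|^{-1}\mathbf 1_{3I}$, where $3I$ is the concentric triple of $I$. It follows that
\begin{equation}\label{area}
\iint\varphi\,\re^{-2}\,da\,db\leq4\int_0^{3/4}\frac{db}{H(b)}\leq C\,\#\TT .
\end{equation}

\emph{Step 3: It\^o's formula.} Since $\partial_rF_\e=-4F_\e/\re$ and $\partial_br=1/2$, we have for fixed $a$
\begin{equation}\label{ito}
d(\varphi F_\e)=\Big[\Big(\varphi_b-\frac{2\varphi}{\re}\Big)F_\e+\varphi f_\e q+\frac14\varphi\,\partial_xf_\e\Big]db+\varphi f_\e\,dg .
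\end{equation}
We integrate in $b$ and then in $a$. The stochastic Fubini theorem applies after stopping when $\sup_a|v|$ becomes large. The boundary term at $b=3/4$ is nonnegative, and the one on $r=0$ vanishes. The martingale term is $N=\int Y\,dg$, where $Y(b)=\int_{-b}^b\varphi f_\e\,da$.

Consider the positive measure $m_b=-\varphi_a\,da+\varphi(b,b)\delta_{a=b}$ on $[-b,b]$. Its mass is $\varphi(-b,b)\leq1$. Since $f_\e=-4q_a$ and $q(-b,b)=0$, integration by parts and the Cauchy--Schwarz inequality give
$$Y=-4\int q\,dm_b,\qquad\int_{-b}^b\varphi f_\e q\,da=-2\int q^2dm_b\leq-\frac{Y^2}8 .$$
So the second term of \eqref{ito} contributes at most $-\langle N\rangle/4$. Next, $G_\e''\leq5(6G_\e)^{2/3}\leq G_\e/\re+C\re^2$, which means that $\partial_xf_\e\leq F_\e/\re+C\re^{-2}$. With \eqref{wt} and \eqref{area} we obtain
\begin{equation}\label{tree}
\frac14\iint\frac{\varphi F_\e}{\re}\,da\,db\leq C\,\#\TT+CR+N-\frac14\langle N\rangle,
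\end{equation}
where
$$R=A(0)+\int_0^1A(t)\,dt,\qquad A(t)=\int_0^1\re^2F_\e(r,v(t,r))\,dr .$$
Note that $R$ does not depend on the tree.

\emph{Step 4: all trees at once.} The process $\exp(N/2-\langle N\rangle/8)$ is a supermartingale. Therefore the $\QQ$-probability that $N-\langle N\rangle/4>4\,\#\TT+x$ for some tree is at most $\sum_n4^ne^{-2n-x/2}\leq Ce^{-x/2}$. By \eqref{dens} the same bound holds for $\rho_\e$.

Let $\nu'$ be defined as $\nu_\e$, with the nonnegative convex potential $(1-\re^2/4)F_\e$. It satisfies \eqref{BL}, so by Jensen's inequality
$$\E_{\nu_\e}e^{A(0)/4}=\big(\E_{\nu'}e^{-A(0)/4}\big)^{-1}\leq e^{\E_{\nu'}A(0)/4}\leq C .$$
Stationarity and convexity now give $\E_{\rho_\e}e^{R/8}\leq C$. Let $\Omega_\TT$ be the union of $I_0\times(1/8,1)$ and of the cells $Q_I$, $I\in\TT$. From \eqref{tree} we conclude that
$$\PP_\e\Big(\exists\,\TT:\ \iint_{\Omega_\TT}\frac{F_\e}{\re}\,dr\,dt>C\,\#\TT+x\Big)\leq Ce^{-cx}.$$
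Each $\Omega_\TT$ is at positive distance from $r=0$. Hence the same bound holds for $\PP$ and $F/r$, first for any finite family of trees, and then for all trees by monotone convergence.

Given $h\in\LL_T$, let $\TT$ consist of $I_0$ and the dyadic $I\subset I_0$ with $|I|>\inf_Ih$. This is a tree, and $\Omega_\TT$ contains $\{t\in I_0,\ h(t)<r<1\}$. Since $h\leq2|I|$ on each such $I$, we have $\#\TT\leq1+4\int_{I_0}dt/h\leq12\int_{I_0}dt/h$. We cover $[-T,T)$ by $16T$ translates of $I_0$ and use stationarity to conclude.
\end{proof}

\section{Uniqueness and stability}\label{s.uniq}
This section is deterministic. Let $\mathbb D=\{t\geq0,\ r>0,\ t+r\leq1\}$. For $p=(t,r)$ and $p'=(t',r')$ in $\mathbb D$, put
$$D(p)=\{p':|r-r'|\leq t-t'\leq r+r'\},\qquad\Lambda(p,p')=\frac{(r+r'+|t-t'|)^2}{rr'} .$$
One checks directly that $4\leq\Lambda(p,p'')\leq\Lambda(p,p')\Lambda(p',p'')$, and that $\Lambda(p,p')\leq16\max(r/r',r'/r)$ when $p'\in D(p)$.

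\begin{lemme}\label{l.chain}
There is an absolute constant $\kappa_1>0$ with the following property. Let $K\geq0$, and let $V\geq0$ be a measurable function on $\mathbb D$ such that
\begin{equation}\label{Vh}
\iint_{\mathbb D\cap\{r>h(t)\}}V^{3/2}r\,dr\,dt\leq\kappa_1\Big(\int_{-5}^5\frac{dt}h+K\Big)\qquad\text{for all }h\in\LL_5 .
\end{equation}
Let $d,S\geq0$ be measurable, with $r^{-1/6}d$ bounded and $d(p)\leq S(p)+\iint_{D(p)}Vd$ on $\mathbb D$. Then
$$\frac{d(p)}{r^{1/6}}\leq C\Big(\frac{e^K}r\Big)^{1/300}\sup_{p'\in\mathbb D}\Lambda(p,p')^{-1/24}\frac{S(p')}{(r')^{1/6}} .$$
\end{lemme}
\begin{proof}
Let $m$ be the measure $V^{3/2}r\,dr\,dt$, and let $\eta>0$ be a small constant. Using lines $t={\rm const}$, cut each cell $Q=Q_I$, $I\subset[0,1)$, into at most $1+m(Q)/\eta$ slabs of $m$-measure at most $\eta$. Number them $0,1,\dots$ in order of decreasing time.

A \emph{chain} is a sequence $p_i=(t_i,r_i)$, $0\leq i\leq n$, with $p_0=p$ and $p_i\in D(p_{i-1})$. Write $\Lambda_i=\Lambda(p_{i-1},p_i)$. For $i\geq1$, let $j_i$ be the slab number of $p_i$, minus that of the last of $p_1,\dots,p_{i-1}$ lying in the same cell if there is one. Time does not increase along a chain, so $j_i\geq0$. Moreover $\eta\sum j_i$ is at most the $m$-measure of the union of the visited cells.

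Put $k(p,p')=(r'/r)^{1/6}V(p')\mathbf 1_{D(p)}(p')$. For dyadic $\ell$, the set $D(p)\cap\{\ell/2<r'\leq\ell\}$ meets at most three cells and has area at most $\ell\min(r,\ell)$. By H\"older's inequality, the integral of $k(p,\cdot)$ over one slab of such a cell is at most
$$C(\ell/r)^{1/6}(\eta/\ell)^{2/3}\big(\ell\min(r,\ell)\big)^{1/3}=C\eta^{2/3}\min(\ell/r,r/\ell)^{1/6}.$$
We sum over the slabs and over $\ell$. For any fixed $p_0,\dots,p_{i-1}$ this gives
\begin{equation}\label{step}
\int k(p_{i-1},p_i)\,2^{-j_i}\Lambda_i^{1/12}\,dp_i\leq C\eta^{2/3}\leq\frac12,
\end{equation}
where the last inequality fixes $\eta$.

Next we bound $\sum j_i$. Let $\phi_i(t)=(r_i+|t-t_i|)^{-1}$ and $h=\min(1,\min_i1/(4\phi_i))$. Then $h\in\LL_5$, and all visited cells lie in $\{r>h(t)\}$. With $R_i=r_i+r_{i-1}$ we have $|t_i-t_{i-1}|\leq R_i$, so
$$\int_\R(\phi_i-\phi_{i-1})_+\leq2\int_0^\infty\Big(\frac1{r_i+x}-\frac1{2R_i+x}\Big)dx=2\log\frac{2R_i}{r_i}\leq C\log\Lambda_i .$$
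Since $\max_i\phi_i\leq\phi_0+\sum(\phi_i-\phi_{i-1})_+$, the hypothesis \eqref{Vh} yields
$$\sum j_i\leq C\kappa_1\eta^{-1}\Big(1+K+\log\frac1r+\sum\log\Lambda_i\Big).$$
For $\kappa_1$ small, every chain therefore satisfies $2^{\sum j_i}\leq C(e^K/r)^{1/300}\prod\Lambda_i^{1/24}$. We use $\Lambda(p,p_n)\leq\prod\Lambda_i$, and apply \eqref{step} to $p_n,\dots,p_1$ in turn. The result is
$$\int\Lambda(p,p_n)^{1/24}\prod_{i=1}^nk(p_{i-1},p_i)\,dp_1\cdots dp_n\leq C2^{-n}(e^K/r)^{1/300}.$$
Now iterate the integral inequality for $r^{-1/6}d$. The remainder tends to zero because $r^{-1/6}d$ is bounded, and the sum of the other terms obeys the stated bound.
\end{proof}

We fix $\kappa_0=\kappa_1/24$ in \eqref{adm}. The second part of the next statement says that a change of the data near the origin is soon forgotten.

\begin{proposition}\label{p.uniq}
Let $\alpha\leq4$, and let $v,v'$ be admissible global solutions.
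\begin{enumerate}
\item[(i)] If they have the same data, they are equal.
\item[(ii)] Let $0<\delta\leq1/16$. Suppose that $v_1=v_1'$ and that $v_0=v_0'$ on $[\delta,1]$. Suppose also that both solutions satisfy \eqref{adm} with $K_5\leq\log(1/\delta)$, and that the H\"older seminorms of order $\frac12-\frac1{600}$ of $v_0,v_0'$ are at most $\delta^{-1/600}$. Then
$$|v(t,r)-v'(t,r)|\leq C\delta^{1/100}r^{1/2}\qquad\text{for }\delta^{1/2}\leq|t|\leq\tfrac14,\quad\tfrac\delta2\leq r\leq1 .$$
\end{enumerate}
\end{proposition}
\begin{proof}
By time reversal we may take $t\geq0$. In case (i) put $\delta=0$. We have $f(r,v)-f(r,v')=V(v-v')$ with $0\leq V\leq5\max(|w|,|w'|)^\alpha$. As $2\cdot5^{3/2}<24$, \eqref{Vh} holds with $K$ the larger of the two constants $K_5$.

Let $z$ be the free wave with the same data as $v-v'$. For $0\leq t\leq1/2$ it vanishes where $r>t+\delta$. Extend $y=v-v'-z$ by zero to $t<0$. Then $y$ is continuous, vanishes at $r=0,1$, and solves $y_{tt}-y_{rr}=-V(v-v')\mathbf 1_{t>0}$ for $0<r<1$. On a characteristic rectangle in $\{0<r\leq1\}$, the alternating sum of the values of $y$ at the vertices is half the integral of the right side. Take the top vertex at $p$, and the two side vertices where the backward rays from $p$ first meet $t=0$, $r=1$ or $r=\eta$. Then let $\eta\to0$.

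On $\{r\geq t+\delta',\ 0\le t\leq1/2\}$ with $\delta'>\delta$, the function $V$ is bounded, so Gronwall's lemma gives $v=v'$ there. On $\mathbb D$ we find that $d=|v-v'|$ and $S=|z|$ satisfy the hypotheses of Lemma~\ref{l.chain}. In case (i) we have $S=0$, so $v=v'$ for $0\leq t\leq1/2$, and we iterate.

In case (ii), the profile of $z$ is supported in $[-\delta,\delta]+2\Z$, and its H\"older seminorm of order $1/6$ is at most $C\delta^{1/3-1/300}$. Hence
$$(r')^{-1/6}S(p')\leq C\delta^{1/3-1/300}\min(1,\delta/r')^{1/6}\,\mathbf 1_{t'\leq r'+\delta}.$$
Let $t\geq\delta^{1/2}$. If $r'<t/4$ and $t'\leq r'+\delta$, then $t'\leq t/2$, and so $\Lambda(p,p')\geq2t/r'$. In that case, and trivially also when $r'\geq t/4$,
$$\Lambda(p,p')^{-1/24}\min(1,\delta/r')^{1/6}\leq C(\delta/t)^{1/24}\leq C\delta^{1/48}.$$
For $p\in\mathbb D$ with $r\geq\delta/2$, the lemma now gives $d(p)\leq Cr^{1/6}\delta^{1/3}\delta^{1/48-1/100}\leq Cr^{1/2}\delta^{1/100}$. Points outside $\mathbb D$ with $t\le1/4$ satisfy $r>t+\delta$, so $v=v'$ there.
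\end{proof}

\section{Global existence on a set of full $\rho$ measure and invariance}
Let $\Sigma\subset\HH^0$ be the set of data of the admissible global solutions which satisfy \eqref{growth}. For $\alpha\leq4$, Proposition~\ref{p.uniq} allows us to define $\Phi(t):u(0)\mapsto u(t)$ on $\Sigma$. From now on $\beta_0\geq\max(1,C_1/\kappa_0)$.

\begin{theoreme}\label{thm2}
\begin{enumerate}
\item[(i)] For all $\alpha>0$ and $\beta>0$ there is a stationary random global solution whose law at each time is $\rho$. Moreover $\rho$-almost every datum has a global solution satisfying \eqref{growth}.
\item[(ii)] Suppose that $\alpha<4$, or that $\alpha=4$ and $\beta\geq\beta_0$. Then $\Sigma$ is a Borel set, $\rho(\Sigma)=1$, and the maps $\Phi(t)$ form a group of Borel bijections of $\Sigma$ preserving $\rho$. The whole family $\PP_\e$ converges to the law of the corresponding solution.
\end{enumerate}
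\end{theoreme}
\begin{proof}
Let $\PP$ be a limit point given by Proposition~\ref{p.tight}. It is carried by a $\sigma$-compact set of global solutions satisfying \eqref{growth}. The data of these solutions form a $\sigma$-compact set of full $\rho$ measure. This proves (i).

For (ii), let $\mathcal S\subset\mathcal X$ be the set of admissible global solutions satisfying \eqref{growth}. It is invariant under time translations. It is Borel, because the equation and the boundary conditions are closed conditions, and the others state that countably many lower semicontinuous functions are finite. We have $\PP(\mathcal S)=1$, where for $\alpha=4$ we use Proposition~\ref{p.mor}.

The continuous map $v\mapsto u(0)$ is injective on $\mathcal S$ by Proposition~\ref{p.uniq}. By the Lusin--Souslin theorem, its image $\Sigma$ and its inverse are Borel. It sends $\PP$ to $\rho$ and conjugates the time translations to $\Phi(t)$, which gives the group property and the invariance. Finally $\PP$ is the image of $\rho$ under the inverse map, so the limit point is unique.
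\end{proof}

For $\alpha<4$ the measures $\rho$ and $\mu$ are equivalent, and Theorem~\ref{thm1} follows in that case.

\section{Global existence on a set of full $\mu$ measure}
In this section $\alpha=4$, so that $\mu$ and $\rho$ are mutually singular. All constants are absolute. The following result completes the proof of Theorem~\ref{thm1}(ii).

\begin{proposition}\label{p.transfer}
If $\beta_0$ is large enough and $\beta\geq\beta_0$, then every $\Phi$-invariant Borel set $\Sigma'\subset\Sigma$ with $\rho(\Sigma')=1$ satisfies $\mu(\Sigma')=1$. In particular $\mu(\Sigma)=1$.
\end{proposition}

For $k\geq1$, let $\GG_k$ be the $\sigma$-algebra generated by $v_0|_{[2^{-k},1]}$ and $v_1$, and let
$$Y_k=\int_{2^{-k}}^1\frac{v_0^6}{r^4}\,dr+\big(2^{k/2}v_0(2^{-k})\big)^6 .$$
The mean of $Y_k$ is $O(k)$ under both $\mu$ and $\rho$. The seminorm $Y_k^{1/6}$ is at most $C\|\partial_rv_0\|_{L^2}$, by Hardy's inequality and the bound $|v_0|\leq r^{1/2}\|\partial_rv_0\|_{L^2}$. Gaussian concentration therefore gives a constant $C_2$ such that
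\begin{equation}\label{conc}
\mu(Y_k>C_2k)\leq Ce^{-ck^{1/3}}.
\end{equation}

\begin{lemme}\label{l.dens}
On $\GG_k$, the measure $\mu$ has a density $D_k>0$ with respect to $\rho$, and $\log D_k\leq C\lambda(1+Y_k)$. If $|v_0-v_0'|\leq\vartheta r^{1/2}$ on $[2^{-k},1]$ with $\vartheta\leq1$, then
$$|\log D_k(u)-\log D_k(u')|\leq C\vartheta\,(k+Y_k(u)).$$
\end{lemme}
\begin{proof}
Let $\delta=2^{-k}$. Let $B$ be the bridge on $[0,\delta]$ from $0$ to $0$, weighted by $\exp(-\int_0^\delta F_\e)$, and put
$$J^\e(x)=-\log\E\exp\Big(-\int_0^\delta\big[F_\e(r,B+xr\delta^{-1/2})-F_\e(r,B)\big]dr\Big).$$
On $\GG_k$, the density $d\rho_\e/d\mu$ is proportional to $\exp(-\int_\delta^1F_\e-J^\e(\delta^{-1/2}v_0(\delta)))$. The function $J^\e$ is even, vanishes at $0$, and is convex by Pr\'ekopa's theorem. So it is nonnegative. We have
$$|F_\e(r,B+y)-F_\e(r,B)|\leq C\lambda r^{-4}(|B|^5+|y|^5)|y|,\qquad\E|B(r)|^5\leq Cr^{5/2},$$
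and Jensen's inequality gives $J^\e(x)\leq C\lambda(1+x^6)$. A subsequence of $J^\e$ thus converges locally uniformly to a convex function $J$ with the same bounds. By convexity, $|J'(x)|\leq C\lambda(1+x^6)$ as well. Dominated convergence gives
$$D_k=c_k\exp\Big(\int_\delta^1F(r,v_0)\,dr+J\big(\delta^{-1/2}v_0(\delta)\big)\Big),$$
and $c_k\leq1$ because $\int D_k\,d\rho=1$. Both assertions follow from this formula.
\end{proof}

The $\rho$-martingale $D_k$ tends to zero almost surely, by singularity. Its time averages behave differently.

\begin{lemme}\label{l.M}
If $\beta_0$ is large enough and $\beta\geq\beta_0$, then $M_k=4\int_0^{1/4}D_k\circ\Phi(t)\,dt$ converges in $L^1(\rho)$.
\end{lemme}
\begin{proof}
Let $k$ be large and $\delta=2^{-k}$. Let $u$ have law $\rho$, and let $u'$ be a conditionally independent copy of $u$ given $\GG_k$. By Proposition~\ref{p.mor} and \eqref{BL}, the corresponding solutions satisfy the hypotheses of Proposition~\ref{p.uniq}(ii) outside an event of probability $C\delta^{4\eta}$. Here $\eta\in(0,1/800]$ is an absolute constant, which in particular does not depend on $\beta$. Put
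$$\xi=\min(D_{k+1},\delta^{-\eta})-\min(D_k,\delta^{-\eta}),\qquad\text{so that }|\xi|\leq\delta^{-\eta}.$$
Since $\lambda=\beta^{-2}$, Lemma~\ref{l.dens} allows us to fix $\beta_0$ so that $Y_j\leq C_2j$ implies $D_j\leq\delta^{-\eta}$ for $j=k,k+1$. By \eqref{conc},
\begin{equation}\label{trunc}
\|\xi-(D_{k+1}-D_k)\|_{L^1(\rho)}\leq\sum_{j=k,k+1}\mu(D_j>\delta^{-\eta})\leq Ce^{-ck^{1/3}}.
\end{equation}
As $D_k$ is a martingale, $\E(\xi|\GG_k)$ obeys the same bound in $L^1(\rho)$.

For $\delta^{1/2}\leq|t|\leq1/4$, Proposition~\ref{p.uniq}(ii), Lemma~\ref{l.dens} and the invariance of $\rho$ give
$$\E|\xi(\Phi(t)u)-\xi(\Phi(t)u')|\leq C\delta^{-\eta}\big(\delta^{4\eta}+k\delta^{1/100}\big).$$
For the remaining times we use $|\xi|\leq\delta^{-\eta}$. Hence
\begin{equation}\label{forget}
\int_{-1/4}^{1/4}\E|\xi(\Phi(t)u)-\xi(\Phi(t)u')|\,dt\leq C\delta^{3\eta}.
\end{equation}

Let $A=4\int_0^{1/4}\xi\circ\Phi(t)\,dt$ and $\zeta(x)=\max(-1,\min(1,\delta^{-\eta}x))$, and set $\Psi_\tau=\zeta(A\circ\Phi(-\tau))$. Since $|x|\leq\delta^\eta+x\zeta(x)$, invariance gives
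$$\E|A|\leq\delta^\eta+4\int_0^{1/4}\E\big[\xi(u)\Psi_\tau(u)\big]\,d\tau .$$
By \eqref{forget}, replacing $\Psi_\tau(u)$ with $\Psi_\tau(u')$ changes the expectation by at most $C\delta^{-2\eta}\delta^{3\eta}$. By conditional independence, $|\E[\xi(u)\Psi_\tau(u')]|\leq\|\E(\xi|\GG_k)\|_{L^1(\rho)}$. Together with \eqref{trunc}, this gives
$$\|M_{k+1}-M_k\|_{L^1(\rho)}\leq C2^{-\eta k}+Ce^{-ck^{1/3}},$$
which is summable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.transfer}]
By inner regularity, it is enough to show that $\mu(\mathcal K)=0$ for every compact $\mathcal K\subset\HH^0\setminus\Sigma'$. Let $O_k$ be the set of $u$ such that, for some $u'\in\mathcal K$,
$$\|v_0-v_0'\|_{L^2(2^{-k},1)}+\|v_1-v_1'\|_{H^{-1}}\leq1/k .$$
The sets $O_k$ are closed, belong to $\GG_k$, and decrease to $\mathcal K$. Let $E_k$ be the set of $u\in\Sigma'$ such that $\Phi(t)u\in O_k$ for some $t\in[0,1/4]$. For $u\in\Sigma'$ this piece of orbit is compact and disjoint from $\mathcal K$. So $E_k$ decreases to the empty set. By invariance of $\rho$,
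$$\mu(\mathcal K)\leq\mu(O_k)=4\int_0^{1/4}\!\!\int(D_k\mathbf 1_{O_k})\circ\Phi(t)\,d\rho\,dt\leq\int_{E_k}M_k\,d\rho .$$
The right side tends to zero by Lemma~\ref{l.M}.
\end{proof}

\section{Global existence for data of arbitrary amplitude}
Under $\mu$, the profile is almost surely H\"older continuous of every order less than $1/2$. The remaining case of Theorem~\ref{thm1}(i) is therefore contained in the next result. Note that the order $1/2$ is the one left invariant by the scaling of the quintic equation.

\begin{theoreme}\label{thm3}
Let $\alpha=4$ and $\lambda>0$. If the profile $g$ is H\"older continuous of every order less than $1/2$, then \eqref{eqv} has a global solution with these data.
\end{theoreme}

The proof rests on an a priori bound with an arbitrarily small loss.

\begin{proposition}\label{p.det}
For every $\theta\in(0,1/5)$ there is $s\in(\frac{1-\theta}2,\frac12)$ with the following property. If the H\"older seminorm of order $s$ of $g$ is at most $A$, then the solution of \eqref{eqe} satisfies
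$$|v(t,r)|\leq C(\theta,A,\lambda)\,\re^{(1-\theta)/2}\qquad\text{for }0\leq t\leq1/2,\quad0\leq r\leq1 .$$
\end{proposition}
\begin{proof}
Choose $s\in(\frac12-\frac\theta6,\frac12)$ so close to $1/2$ that $\gamma=(1-s)/s$ satisfies
$$\gamma_1:=3-\tfrac52\gamma>0,\qquad\gamma_2:=\theta(1-\tfrac\gamma2)-(\gamma-1)>0 .$$
We work on $|a|\leq b\leq3/2$, and abbreviate $F_\e(\langle r\rangle,x)$ and $f_\e(\langle r\rangle,x)$ to $F(x)$ and $f(x)$. Let $b_0\in[-1,1]$ and $\delta\in(0,1]$. Implicit constants depend only on $\theta,A,\lambda$.

\emph{Step 1: the weight and the decomposition.} Put
$$L=\big(\re^2+(b-b_0)^2/36\big)^{1/2},\qquad\varphi=e^{-6b}\re^3L^{\theta-3}\lesssim\re^\theta .$$
Then $|\nabla^j\log\varphi|\lesssim\re^{-j}$ for $j=1,2$, and $\varphi_b/\varphi\leq-6+7/(4\re)$. We have $\partial_rF=-4F/\re$ for $r<1$, and $\partial_rF\leq8F$ for $1<r\leq3/2$. Hence
\begin{equation}\label{signs}
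\varphi_a\leq-\frac{\theta\varphi}{2\re},\qquad\varphi_bF+\frac12\varphi\,\partial_rF\leq-\frac{\varphi F}{4\re}.
\end{equation}
Define $\ell(a,b)$ by $\ell^s=\delta\re^{1/2}\varphi^{1/4}$. Then $\ell\lesssim\re$ and $|\nabla^j\ell|\lesssim\ell\re^{-j}$ for $j=1,2$. Let $\tilde g(a,b)$ be the value at $b$ of a standard mollification of $g$ at scale $\ell(a,b)$, and let $z=g(b)-\tilde g$. The chain rule gives
$$|z|\lesssim\ell^s,\qquad|\tilde g_b|\lesssim\ell^{s-1},\qquad|\tilde g_{ab}|\lesssim\ell^{s-1}/\re .$$
Moreover $\varphi\ell^{2s-2}\lesssim\delta^{-2\gamma}(\re/L)^{\gamma_1}L^{\gamma_2-1}$, so that
\begin{equation}\label{cost}
\int_{t=0}\varphi\ell^{2s-2}\,dr+\iint\frac{\varphi\ell^{2s-2}}{\re}\,da\,db\lesssim\delta^{-2\gamma}.
\end{equation}
Set $y=v-z$. By \eqref{dal}, $y_b=q+\tilde g_b$, and therefore
\begin{multline}\label{ident}
\partial_b\big(\varphi F(y)\big)+\partial_a\big(2\varphi y_b^2\big)=\varphi_bF(y)+\tfrac12\varphi\,(\partial_rF)(y)+2\varphi_ay_b^2\\
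+\varphi y_b\big(f(y)-f(v)+4\tilde g_{ab}\big).
\end{multline}

\emph{Step 2: the energy inequality.} Let $\bar y=\min(|y|,1/\e)$, and put
$$\mathcal B=\frac\varphi{\re}\Big(y_b^2+\frac{\bar y^6}{\re^4}\Big),\qquad\mathcal E(b_1)=\sup_{|a|\leq b_1}\int_{|a|}^{b_1}\varphi y_b^2\,db .$$
We integrate \eqref{ident} over $\{|a|\leq b\leq b_1,\ a\leq a_1\}$. The boundary terms with an unfavourable sign lie on $t=0$ and $r=0$. On $t=0$ we have $y_b=\tilde g_b$, which is covered by \eqref{cost}. We also have $|y|\lesssim\re^s$ there, so $\varphi F(y)\lesssim\re^{\theta+6s-4}$ has a bounded integral. On $r=0$ only $\varphi F(y)$ matters. There $|y|\lesssim\e^{1/2}$, so its integral is $O(\e^{-1}\int\varphi\,db)=O(1)$.

In the interior, $|f(y)-f(v)|\lesssim\re^{-4}\bar y^4|z|+\re^{-4}|z|^5$, and
$$\re^{-4}|z|^5+|\tilde g_{ab}|\lesssim\ell^{s-1}/\re .$$
The last two terms are handled by Young's inequality, \eqref{signs} and \eqref{cost}. We arrive at
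\begin{equation}\label{en}
\int_{|a_1|}^{b_1}\varphi y_b^2(a_1,b)\,db+\iint\mathcal B\lesssim\delta^{-2\gamma}+\iint\varphi\,\re^{-4}\bar y^4|z||y_b| .
\end{equation}

\emph{Step 3: the main error term.} Fix $a$, and cut the segment $|a|\leq b\leq b_1$ into pieces on which the ratio of the extreme values of $\re$ is between $2$ and $4$. If this ratio is less than $2$ on the whole segment, keep it as a single piece. On a piece, $\re$ and $\varphi$ are comparable to constants $R$ and $\varphi_0$. Put
$$P=R^{-4}\int\bar y^6\,db,\qquad U=\int y_b^2\,db,\qquad X=R^{-1/2}\max\bar y .$$
We have $\max\bar y^4\leq\min\bar y^4+4\int\bar y^3|y_b|$. We bound the minimum by the mean or, for a short single piece, by the estimate $|y|\lesssim\re^s$ at $b=|a|$. This gives $X^4\lesssim(PU)^{1/2}+P^{2/3}+R^{4s-2}$. Thus, on the piece,
\begin{align*}
\int\varphi\,\re^{-4}\bar y^4|z||y_b|\,db&\lesssim\delta\varphi_0^{5/4}R^{-1}X(PU)^{1/2}\\
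&\lesssim\delta\varphi_0^{1/4}\big(U^{1/4}+U^{1/6}+R^{s-1/2}\big)\,\frac{\varphi_0(P+U)}R\\
&\lesssim\delta\big(1+\mathcal E(b_1)\big)^{1/4}\int\mathcal B\,db .
\end{align*}
In the last line we used $\varphi_0U\lesssim\mathcal E(b_1)$ and $\varphi_0\lesssim R^\theta$.

By \eqref{en}, there is consequently $C_0$ such that
$$C_0\delta\big(1+\mathcal E(b_1)\big)^{1/4}\leq1\quad\Longrightarrow\quad\mathcal E(b_1)\leq C_0\delta^{-2\gamma}.$$
Since $\gamma<2$, we can fix $\delta$ with $C_0\delta(1+2C_0\delta^{-2\gamma})^{1/4}\leq1$. The function $\mathcal E$ is continuous and $\mathcal E(0)=0$. So $\mathcal E(3/2)\lesssim1$, uniformly in $\e$ and $b_0$.

Finally, given $(t,r)$, choose $b_0=t-r$. On the line $a=b_0$ the weight $\varphi$ is comparable to $\re^\theta$. The Cauchy--Schwarz inequality along this line gives $|y(t,r)|\lesssim\re^s+\re^{(1-\theta)/2}$. As $|z|\lesssim\re^{1/2}$, the proposition follows.
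\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
For the solution of \eqref{eqe}, set
$$\Pi(t,x)=\int_1^{\langle x\rangle}f_\e(r,v(t,r))\,dr,\qquad\Gamma_\e(t,x)=g(x+t)-\frac12\int_0^t\Pi(\tau,x+t-\tau)\,d\tau .$$
By d'Alembert's formula,
$$v=\Gamma_\e(t,r)-\Gamma_\e(t,-r),\qquad v_t=\partial_r\big(\Gamma_\e(t,r)+\Gamma_\e(t,-r)\big).$$
So $\Gamma_\e(t,\cdot)$ is, up to a constant, the profile at time $t$.

For $0\leq t\leq1/2$, Proposition~\ref{p.det} gives $|f_\e|\lesssim r^{-m}$ with $m=(3+5\theta)/2<2$. Hence $|\Pi(t,x)|\lesssim\langle x\rangle^{1-m}$ and $|\Pi(t,x)-\Pi(t,x')|\lesssim|\langle x\rangle^{1-m}-\langle x'\rangle^{1-m}|$. For $0<\eta\le1$ we have
$$\sup_{x_0}\int_{x_0}^{x_0+\eta}\langle x\rangle^{1-m}dx+\int_0^2\big|\langle x+\eta\rangle^{1-m}-\langle x\rangle^{1-m}\big|\,dx\lesssim\eta^{2-m}.$$
The first term controls the increments of $\Gamma_\e$ along the lines $x+t={\rm const}$, and the second controls those in $x$. So $\Gamma_\e$ is bounded in $C^{(1-5\theta)/2}([0,1/2]\times\R)$, uniformly in $\e$.

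Thus any order less than $1/2$ is attained on a time interval of length $1/2$, provided that the initial profile is bounded in some order closer to $1/2$. Given $T$ and $s_*<1/2$, we choose these orders backwards from the last of finitely many time steps, and argue in the same way for negative times. The hypothesis on $g$ then shows that $\Gamma_\e$ is bounded in $C^{s_*}([-T,T]\times\R)$.

By the Arzel\`a--Ascoli theorem, a subsequence converges in all these spaces. Since $C^{s_*}(\R/2\Z)\subset H^\sigma(\R/2\Z)$ for $\sigma<s_*$, the corresponding solutions converge in $\mathcal X$. The equation passes to the limit in $0<r<1$, so the limit is a global solution with the given data.
\end{proof}

\end{document}
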